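\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Ornstein--Uhlenbeck flows with long correlation time]{Eddy diffusivity and Lagrangian chaos of planar Ornstein--Uhlenbeck flows with long correlation time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
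We determine, up to constants, the eddy diffusivity of a planar array of vortices whose amplitudes are Ornstein--Uhlenbeck processes with long correlation time $1/\alpha$. It is of order $(\kappa+\alpha)^{3/13}$, uniformly in the molecular diffusivity $\kappa\in[0,1]$. For superpositions of such processes, $\alpha$ is replaced by the power spectrum at the turnover frequency, so the exponent that governs transport at large Kubo number is not universal. We also prove that the Lyapunov exponent of every nondegenerate Ornstein--Uhlenbeck flow on the two-dimensional torus is of order $\alpha^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a passive scalar in two space dimensions, solving
\begin{align}\label{eq:scalar}
\partial_tT+u\cdot\nabla T=\kappa\Delta T,\qquad \kappa\in[0,1],
\end{align}
in a random incompressible velocity field of the form
\begin{align}\label{eq:u}
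u(t,x)=\sum_j\eta_j(t)u_j(x),\qquad u_j=\nabla^\perp\varphi_j,\qquad\nabla^\perp=(-\partial_{x_2},\partial_{x_1}).
\end{align}
The amplitudes $\eta_j$ are independent centred stationary Gaussian processes of unit variance. The basic example is the Ornstein--Uhlenbeck process, with covariance $e^{-\alpha|t|}$. The eddies have size and turnover time of order one, so $1/\alpha$ is the \emph{Kubo number}.

Flandoli, Galeati and Luo \cite{FGL} showed that a velocity field which is white in time can act on $T$ as an additional diffusion. Pappalettera \cite{Pa} extended this to Ornstein--Uhlenbeck amplitudes, uniformly in $\kappa$, provided that $\alpha$ is large. In our units his eddy diffusivity is $\alpha^{-1}\sum_ju_j\otimes u_j$, the time integral of the Eulerian covariance. The correlation time is still much shorter than the turnover time there, and the white noise picture survives.

This paper treats the opposite regime $\alpha\leq1$, in which a particle may run many times around a closed streamline before the field changes. No expansion around white noise is available. We find the order of magnitude of the two basic transport coefficients of the flow, the eddy diffusivity and the rate of stretching.

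For the eddy diffusivity we take an infinite array of overlapping vortices. Let $\LL$ be the triangular lattice with unit spacing and let $\varphi_j=\varphi(\cdot-j)$, $j\in\LL$. We assume the following.
\begin{itemize}
\item[(H1)] The function $\varphi$ is smooth and nonnegative, it vanishes outside the hexagon spanned by the six neighbours of the origin, and $\sum_j\varphi_j>0$ everywhere.
\item[(H2)] Each $\eta_j$ has covariance $\rho(t)=\int e^{-\alpha|t|}\mu(d\alpha)$, where $\mu$ is a probability measure on $[0,\infty)$ with $\mu([0,1])\geq1/2$.
\end{itemize}
A smooth radial bump which is positive exactly on the open disc of radius $3/4$ satisfies (H1). Condition (H2) says that $\eta_j$ is a superposition of Ornstein--Uhlenbeck processes, and that at least half of its variance is slow. The relevant parameter will be
\begin{align}\label{eq:eps}
\eps=\kappa+\eps_\rho,\qquad \eps_\rho=\int_0^\infty\rho(t)\cos t\,dt=\int\frac{\alpha}{1+\alpha^2}\,\mu(d\alpha).
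\end{align}
Thus $\eps_\rho$ is the power spectrum of the amplitudes at the turnover frequency.

Let $dX_t=u(t,X_t)dt+\sqrt{2\kappa}\,dB_t$, with $X_0$ uniform in a cell of $\LL$. For a unit vector $e$, the eddy diffusivity on the time scale $1/\lambda$ is
\begin{align}\label{eq:D}
D_\lambda=\frac{\lambda^2}{2}\int_0^\infty e^{-\lambda t}\,\EE\big[(e\cdot(X_t-X_0))^2\big]\,dt .
\end{align}
Equivalently, $D_\lambda$ is the mean flux down the gradient for the solution of \eqref{eq:scalar} with $T_0=e\cdot x$, averaged in time with weight $\lambda e^{-\lambda t}$. Whenever $\EE[(e\cdot(X_t-X_0))^2]/2t$ converges as $t\to\infty$, its limit is $\lim_{\lambda\to0}D_\lambda$.

\begin{theorem}[Eddy diffusivity]\label{thm:D}
Assume \emph{(H1)} and \emph{(H2)}. There are constants $0<c<C<\infty$, depending only on $\varphi$, such that for all $\kappa\in[0,1]$, $\lambda\in(0,1]$ and unit vectors $e$,
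\begin{align*}
c\big(\lambda^{3/7}+\eps^{3/13}\big)\leq D_\lambda\leq C\big(\lambda^{3/7}+\eps^{3/13}\big).
\end{align*}
\end{theorem}

For Ornstein--Uhlenbeck amplitudes with $\alpha\leq1$ this gives
\begin{align}\label{eq:OUlaw}
D_\lambda\asymp(\kappa+\alpha)^{3/13}\qquad\text{for all }0<\lambda\leq(\kappa+\alpha)^{7/13},
\end{align}
including the case $\kappa=0$. The eddy diffusivity therefore tends to zero with $\alpha$ and $\kappa$, whereas the formula valid for large $\alpha$ diverges. The diffusive regime sets in long before the field decorrelates. At earlier times the mean square displacement grows like $t^{4/7}$, in the averaged sense of \eqref{eq:D}.

Transport at large Kubo number $\mathrm{Ku}$ is usually described by an exponent $\gamma$, defined by $D\asymp\mathrm{Ku}^{\gamma-1}$ at $\kappa=0$. For $0<H\leq1/2$ and small $\omega=1/\mathrm{Ku}$, the covariance $\rho(t)=\exp(-|\omega t|^{2H})$ satisfies (H2). The tail of the symmetric stable density gives $\eps_\rho\asymp\omega^{2H}$, and so
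\begin{align}\label{eq:gamma}
\gamma=1-\frac{6H}{13}.
\end{align}
The Ornstein--Uhlenbeck value is $10/13$, and every value in $[10/13,1)$ occurs for the same vortices.

Our second result concerns stretching, and it needs no lattice structure. Consider \eqref{eq:u} on the torus $\T^2$, with finitely many smooth $\varphi_j$ and Ornstein--Uhlenbeck amplitudes of rate $\alpha$. Let $X_t(x)$ be the flow of $u$. By subadditivity the Lyapunov exponent
\begin{align*}
\mathsf L(\alpha)=\lim_{t\to\infty}\frac1{t\,|\T^2|}\,\EE\int_{\T^2}\log\|\nabla X_t(x)\|\,dx
\end{align*}
exists.

\begin{theorem}[Lagrangian chaos]\label{thm:L}
Assume that the vectors $\nabla\varphi_j(x)$ span $\R^2$ at every $x\in\T^2$. There are constants $0<c<C<\infty$, depending only on the $\varphi_j$, such that
\begin{align*}
c\,\alpha^{1/3}\leq\mathsf L(\alpha)\leq C\alpha^{1/3}\qquad\text{for all }\alpha\in(0,1].
\end{align*}
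\end{theorem}

For example, take the four functions $\cos x_i$, $\sin x_i$, $i=1,2$. Then $u\cdot\nabla u$ is a gradient, and $u$ is a stationary solution of the Navier--Stokes equations with viscosity $\alpha$ and force $\sqrt{2\alpha}\sum_ju_j\dot W_j$. The Lagrangian Lyapunov exponent of this solution is thus of order $\mathrm{Re}^{-1/3}$ in units of the turnover time.

Let us compare these statements with earlier work. Trapping in planar random flows was observed numerically by Kraichnan \cite{Kr}. Its connection with percolation is due to Gruzinov, Isichenko and Kalda \cite{GIK,IK,Is}, who argued heuristically as follows. The large streamlines at level $h$ have diameter $h^{-4/3}$ and length $h^{-7/3}$, and the eddy diffusivity is of the order of the level $h$ at which they begin to exchange particles. For a frozen field the balance $h^2=\kappa h^{-7/3}$ gives $\kappa^{3/13}$. For a field which varies smoothly at frequency $\omega$, the balance $h=\omega h^{-7/3}$ gives $\gamma=7/10$. Fannjiang and Papanicolaou \cite{FP} derived the frozen law from variational principles, assuming unproved properties of level lines. The frozen field is the degenerate case $\mu=\delta_0$ of Theorem \ref{thm:D}; our subject is the effect of time dependence.

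Simulations of time-dependent fields have given values of $\gamma$ near $0.8$ \cite{Ot} and near $0.7$ \cite{RM}, and it has been reported that $\gamma$ is insensitive to the form of the time correlation \cite{PPG}. Formula \eqref{eq:gamma} shows that this is false for the fields considered here. On the rigorous side, invariance principles for Markovian flows are known even without molecular diffusion \cite{CX,FK,KLO}. They do not identify the order of the diffusivity at large Kubo number.

Positivity of the Lagrangian Lyapunov exponent for stochastic fluid models was proved by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1}. We use their relation between Lyapunov exponents and Fisher information \cite{BBP2}. The power $1/3$ is the one found by Pinsky and Wihstutz \cite{PW} for noisy nilpotent systems, and by Baxendale and Goukasian \cite{BG} for small white noise perturbations of a fixed Hamiltonian system. In Theorem \ref{thm:L} the Hamiltonian itself wanders through all its bifurcations, and no noise acts directly on the particle.

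Theorem \ref{thm:D} has two limitations. It needs the triangular lattice, because we use its arm exponents \cite{SW} in the sharp form of \cite{DGLZ}. It also does not cover amplitudes which are differentiable in time, so it neither proves nor contradicts the value $7/10$ for those.

\subsection{Structure of the paper}

Section \ref{sec:prelim} introduces the corrector and lists the facts from percolation theory that we use.

In Section \ref{sec:est} we build approximations of the coordinate $e\cdot x$ adapted to the level lines of the stream function. They are constant along the lines of level larger than $h$, and vary slowly along the unbounded network formed by the remaining lines. Resampling the percolation configuration makes them regular in the amplitudes. A commutator in the spirit of H\"ormander then shows that randomness of the amplitudes moves particles across level lines as effectively as molecular diffusion does.

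Section \ref{sec:main} contains the proofs of the two theorems. As in the variational method of \cite{AM,FP}, both bounds in Theorem \ref{thm:D} come from test functions. The proof of Theorem \ref{thm:L} is independent of the rest of the paper.

Section \ref{sec:perc} proves the percolation estimate behind the construction, Proposition \ref{prop:perc}. It says that the network of near-critical level lines has no substantial shortcuts.

\section{Notation and preliminaries}\label{sec:prelim}

Except in Section \ref{ssec:chaos}, we work in the setting of Theorem \ref{thm:D}. Constants $c,C$ may change from line to line.

\subsection{The model}

Put $S=\sum_j\varphi_j$ and $\beta_j=\varphi_j/S$, and fix $K\geq1$ with $K^{-1}\leq S\leq K$. By (H1), the only nonzero weights $\beta_j$ on a triangle, edge or site of $\LL$ are those of its vertices.

The stochastic flow preserves area. Hence $u(t,X_t)$ has the law of $u(0,X_0)$, even conditionally on $B$, and $\|X_t-X_0\|_{L^4}\leq C(t+\sqrt t)$.

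We may assume that $\kappa>0$ and that $\mu=\sum_m\mu_m\delta_{\alpha_m}$ has finite support. Indeed, approximate a general pair $(\kappa,\mu)$ by such pairs, discretizing $[0,1]$ and $(1,\infty)$ separately. The covariances converge locally uniformly, so the amplitudes can be coupled to converge almost surely in $L^2_{\rm loc}(\R)$. The trajectories then converge by Gr\"onwall's lemma. By the fourth moment bound, $D_\lambda$ converges for each fixed $\lambda$.

We can thus write $\eta_j=\sum_m\sqrt{\mu_m}\,\xi_{j,m}$, where the $\xi_{j,m}$ are independent Ornstein--Uhlenbeck processes of unit variance and rates $\alpha_m$. The \emph{slow} amplitudes and stream function are
\begin{align*}
\zeta_j=\sum_{\alpha_m\leq1}\sqrt{\mu_m}\,\xi_{j,m},\qquad \psi=\sum_j\zeta_j\varphi_j .
\end{align*}
The $\zeta_j$ are i.i.d.\ Gaussian with variance in $[1/2,1]$. We split
\begin{align*}
A=u\cdot\nabla=A_0+A_1,\qquad A_0=\nabla^\perp\psi\cdot\nabla .
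\end{align*}
For a single Ornstein--Uhlenbeck process, $\zeta=\eta$ and $A_1=0$.

\subsection{Functional analytic preliminaries}

A function $F(x,\xi)$ is \emph{stationary} if it is invariant under simultaneous lattice shifts of $x$ and $\xi$. We write $\av F$ for its average over $x$ in a cell and over i.i.d.\ standard Gaussian $\xi$, and $\|F\|^2=\av{|F|^2}$. Gradients of stationary functions have mean zero, and $A_0$, $A_1$ are antisymmetric. With $\partial_{j,m}=\partial/\partial\xi_{j,m}$, set
\begin{align*}
\cE(F,G)=\lambda\av{FG}+\kappa\av{\nabla F\cdot\nabla G}+\sum_{j,m}\alpha_m\av{\partial_{j,m}F\,\partial_{j,m}G},\qquad\cE(F)=\cE(F,F).
\end{align*}
Let $\cH$ be the space of stationary functions with $\cE(F)<\infty$. The space $\mathcal C$ of stationary functions which are locally polynomials in finitely many $\xi_{j,m}$, with smooth coefficients, is dense in $\cH$. We extend $\cE$ to functions $e\cdot x+F$ by keeping only the stationary part $F$ in the term with $\lambda$.

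Call a function \emph{slow} if it depends only on $x$ and $\zeta$. For such functions write $\partial_j=\partial/\partial\zeta_j$ and $|\partial F|^2=\sum_j|\partial_jF|^2$. Both $\sum_{\alpha_m\leq1}\mu_m\alpha_m$ and $\sum_{\alpha_m>1}\mu_m/\alpha_m$ are at most $2\eps_\rho$. Therefore, for slow stationary $F$,
\begin{align}\label{eq:slow}
\cE(F)\leq\lambda\|F\|^2+2\eps\big(\|\nabla F\|^2+\|\partial F\|^2\big).
\end{align}
If $f$ is slow with stationary gradient and $G\in\cH$, Gaussian integration by parts in the remaining variables gives
\begin{align}\label{eq:fast}
|\av{G\,A_1f}|=\Big|\sum_j\sum_{\alpha_m>1}\sqrt{\mu_m}\,\av{(u_j\cdot\nabla f)\,\partial_{j,m}G}\Big|\leq C\eps^{1/2}\|\nabla f\|\,\cE(G)^{1/2}.
\end{align}
In particular $\av{G\,A_1f}=0$ when $G$ is slow.

\subsection{The corrector}

The next lemma is standard, see \cite{KLO}. We include the argument because our field is unbounded and only lattice stationary.

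\begin{lemma}\label{lem:corr}
There is $\chi\in\cH$, with finite moments of all orders, such that $\theta=e\cdot x+\chi$ satisfies $D_\lambda=\cE(\theta)$ and
\begin{align}\label{eq:corr}
\cE(\theta,G)=\av{G\,A\theta}\qquad\text{for all }G\in\cH\cap L^4.
\end{align}
\end{lemma}

\begin{proof}
The process $(X_t,\xi(t))$ defines a semigroup $P_t$ on stationary functions, which is contractive in every $L^p$. On $\mathcal C$ its generator is
\begin{align*}
\mathcal G=A+\kappa\Delta+\sum_{j,m}\alpha_m(\partial_{j,m}^2-\xi_{j,m}\partial_{j,m}),
\end{align*}
and $\av{F(\lambda-\mathcal G)F}=\cE(F)$.

We check that $\mathcal C$ is a core. Let $F\in L^2$ be orthogonal to $(\lambda-\mathcal G)\mathcal C$. Multiplication by $u$ changes the degree of a Wiener chaos by one, and has norm at most $C\sqrt{n+1}$ on the $n$th chaos. Since $\kappa>0$, every chaos component of $F$ then lies in $\cH$. Let $\Pi_N$ multiply the $n$th chaos by $\min\{1,(2-n/N)_+\}$, so that $\|[\Pi_N,u]\|\leq CN^{-1/2}$. Testing with $\Pi_N^2F$ gives
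\begin{align*}
\cE(\Pi_NF)=\av{[\Pi_N,u]F\cdot\nabla\Pi_NF}\leq CN^{-1/2}\|F\|\,\|\nabla\Pi_NF\| .
\end{align*}
Hence $\cE(\Pi_NF)\to0$ and $F=0$.

Put $\chi=\int_0^\infty e^{-\lambda t}P_t(u\cdot e)\,dt$. Approximating $\chi$ from the core gives $\chi\in\cH$, equation \eqref{eq:corr}, and $\cE(\chi)=\av{\chi\,u\cdot e}$. Finally, $e\cdot(X_t-X_0)$ is the sum of $\int_0^te\cdot u(s,X_s)ds$ and $\sqrt{2\kappa}\,e\cdot B_t$. These are uncorrelated, because $u(s,X_s)$ is centred conditionally on $B$. Computing the Laplace transforms of their variances, we get $D_\lambda=\av{\chi\,u\cdot e}+\kappa=\cE(\theta)$.
\end{proof}

\subsection{Percolation on the triangular lattice}

For lattice events we use oblique coordinates, in which $\LL=\mathbb Z^2$, and the supremum norm. The second coordinate is the \emph{height}, $\Lambda_n=[-n,n]^2$, and integer parts are omitted. Colour the sites independently, $+$ with probability $p$ and $-$ otherwise. An \emph{arm} is a monochromatic path crossing an annulus. We use the following facts.
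\begin{itemize}
\item[(P1)] At $p=1/2$, two arms of opposite colours from $\Lambda_r$ to $\partial\Lambda_n$ have probability $\asymp(r/n)^{1/4}$. For arms from the two ends of an edge, the order $n^{-1/4}$ is unchanged if they must land on prescribed sides of $\Lambda_n$ and continue along prescribed disjoint corridors of width and length of order $n$.
\item[(P2)] Let $|p-1/2|\,n^{3/4}\leq c_0$, a small constant. Four alternating arms from the neighbours of a site to distance $n$ have probability at most $Cn^{-5/4}$. In a half-plane, two and three alternating arms from distance $r$ to distance $n$ of a boundary point have probability at most $Cr/n$ and $C(r/n)^2$ respectively.
\item[(P3)] If $p=1/2-t$ with $t>0$, and $n\geq2r$, a $+$ arm from $\Lambda_r$ to $\partial\Lambda_n$ has probability at most $C\exp(-cnt^{4/3})$.
\end{itemize}
The critical two-arm and four-arm probabilities are given up to constants by \cite[Theorems 1.2 and 1.3]{DGLZ}. The rest is Kesten's theory \cite{Ke}, in the form of \cite{No}: arm separation and quasi-multiplicativity, the half-plane exponents, stability of arm events below the correlation length, and uniform exponential decay above it. The correlation length is $\asymp|p-1/2|^{-4/3}$ by Kesten's relation and the four-arm estimate.

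\section{Useful estimates}\label{sec:est}

\subsection{The network of level lines}

Give every site a \emph{label} in $\{0,\pm1,\pm2\}$. A site with label $0$ is \emph{grey}. Any other site has the colour of the sign of its label, and it is \emph{marked} if the label is $\pm2$. An edge is \emph{closed} if its two ends are both $+$ or both $-$, and \emph{open} otherwise. A triangle is \emph{good} if its three vertices are marked and do not all have the same colour.

A \emph{route} is a sequence of open edges in which consecutive edges are distinct sides of a common triangle. We identify edges with their midpoints and draw routes as polygonal lines. The \emph{cost} of a route is the number of its steps that are made in good triangles. Routes divide the open edges into components, and $d(b,b')$ denotes the least cost of a route from $b$ to $b'$.

A lattice path is \emph{strictly $+$} if all its sites are $+$, and \emph{weakly $+$} if all its sites are $+$ or grey; likewise for $-$. Every open edge has an end which is not $-$ and an end which is not $+$. So every route is accompanied by a weakly $+$ path and a weakly $-$ path. Let $\cA(n)$ be the event that paths of both these kinds join $\partial\Lambda_2$ to $\partial\Lambda_n$. It is the sure event for $n\leq2$, and it does not depend on the labels in $\Lambda_1$.

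\begin{proposition}\label{prop:perc}
Let the labels be i.i.d.\ with a symmetric law, and let a site be grey with probability $2q$.
\begin{itemize}
\item[(i)] There is $c_1>0$ such that $\PP(\cA(n))\leq Cn^{-1/4}$ whenever $qn^{3/4}\leq c_1$.
\item[(ii)] Suppose that a site which is not grey is marked with probability at least $p_*>0$. There are $c_*\in(0,c_1]$ and $a_*$, depending only on $p_*$, with the following property. If $a\geq a_*$ and $qa^{3/4}\leq c_*$, there is a random integer $k_*\geq1$, depending only on the labels outside $\Lambda_a$, such that $\PP(k_*>k)\leq Ce^{-k}$ and, for all $k\geq k_*$, every route from $\Lambda_a$ to $\partial\Lambda_{ka}$ has cost at least $c\,k\,a^{7/4}$.
\end{itemize}
\end{proposition}

The proof is postponed to Section \ref{sec:perc}.

\subsection{Coordinates adapted to the level lines}

Fix a small $h>0$. The constants of this subsection do not depend on $h$. We use the \emph{levels} $s=0$ and $s=\pm2^kh$, for integers $k\geq0$ with $2^kh<2$. Level $s$ has width $w=\max(|s|,h)$ and an interval $J_s$. We take $J_0=(-2h,2h)$ and $J_s=(s/2,2s)$ for $s>0$, except that $J_s=(s/2,\infty)$ for the top level. Negative levels are always treated by replacing $\zeta$ with $-\zeta$. The set $\{\psi\in J_s\}$ is the \emph{band} of level $s$.

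For each level we draw labels $\sigma_j$, independently given $\zeta$, with
\begin{align*}
\PP(\sigma_j=i\mid\zeta)=p_i(\zeta_j),\qquad p_i=r_i^2,\qquad |r_i'|\leq C/w,\qquad|r_i''|\leq C/w^2 .
\end{align*}
We choose these smooth partitions of unity as follows.
\begin{itemize}
\item For $s=0$ the rule is symmetric under a change of sign. The site is grey if $|\zeta_j|\leq2Kh$, and it is not grey if $|\zeta_j|\geq4Kh$. A colour always agrees with the sign of $\zeta_j$. The function $p_2$ is a fixed nonzero bump supported in $[1,2]$.
\item For $s>0$ there are no marks. The site is $-$ if $\zeta_j\leq s/(4K)$, and only if $\zeta_j<s/(2K)$. It is $+$ if $\zeta_j\geq4Ks$, and only if $\zeta_j>2Ks$. At the top level no site is $+$.
\end{itemize}
Since $\psi=S\sum_j\beta_j\zeta_j$, the band meets no closed edge and no triangle without an open side, and every site in the band is grey.

For a function $F$ of the labels put $\bar F=\EE[F\mid\zeta]$. Then
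\begin{align}\label{eq:bessel}
|\partial\bar F|^2\leq Cw^{-2}\,\EE[F^2\mid\zeta].
\end{align}
Indeed, if $F$ depends on finitely many labels then $\partial_j\bar F=\EE[F\ell_j\mid\zeta]$, where $\ell_j=(p_{\sigma_j}'/p_{\sigma_j})(\zeta_j)$. Given $\zeta$, the $\ell_j$ are independent and centred, with variance $4\sum_i(r_i')^2\leq Cw^{-2}$. So \eqref{eq:bessel} is Bessel's inequality, and it extends to all $F\in L^2$ by approximation.

At level $0$ we have $q\leq Ch$. We fix $a=\lfloor ch^{-4/3}\rfloor$ with $c$ so small that $qa^{3/4}\leq c_*$, and we take $h\leq1/(8K)$ so small that $a\geq a_*$. Then $\PP(\cA(a))\leq Ch^{1/3}$.

\begin{lemma}\label{lem:pot}
For every unit vector $e$ and level $s$ there is a function $\Phi_s(x,\sigma)$ such that $\Phi_s-e\cdot x$ is stationary and the following hold.
\begin{itemize}
\item[(a)] For $s\neq0$, $\Phi_s$ is locally constant on its band. The function $\Phi_0$ is smooth on its band, and there $\nabla^\perp\Phi_0=\sum_jc_ju_j$. The coefficient $c_j(x,\sigma)$ is smooth in $x\in\R^2$ and vanishes outside the hexagon around $j$.
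\item[(b)] If $x$ lies in a triangle with a vertex at the origin, then
\begin{align*}
|\Phi_s-e\cdot x|\leq R_s,\qquad|c_j|+|\nabla c_j|\leq Ch\mathbf 1_{\cA(a)} .
\end{align*}
Here $R_s\geq1$ depends only on the labels outside $\Lambda_1$, has exponential tails, and satisfies $\EE R_s^2\leq Cw^{-7/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first define $\Phi_s$ on open edges. Let $\mathcal R$ be the supremum of the $n$ for which $\cA(n)$ occurs. The component of an open edge in $\Lambda_1$ has diameter at most $C\mathcal R$.

For $s>0$, let $\Phi_s(b)$ be the minimum of $e\cdot b'$ over the component of $b$, and take $R_s=C\mathcal R$. Compare with the symmetric labelling in which $j$ is grey when $|\zeta_j|<4Ks$. Proposition \ref{prop:perc}(i) gives $\PP(\mathcal R\geq n)\leq Cn^{-1/4}$ for $n\leq r=cs^{-4/3}$. A weakly $+$ path uses only sites with $\zeta_j>s/(4K)$. By (P3) and independence, $\PP(\mathcal R\geq n)\leq Cr^{-1/4}e^{-cn/r}$ for $n\geq4r$. Hence $\EE\mathcal R^2\leq Cr^{7/4}\leq Cs^{-7/3}$. When $s$ is of order one, which includes the top level, (P3) alone suffices.

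For $s=0$, use the same definition on components of diameter at most $10a$. On the other components put
\begin{align*}
\Phi_0(b)=\inf_{b'}\big\{e\cdot b'+C_*a^{-3/4}d(b,b')\big\},
\end{align*}
the infimum being over the component of $b$. Such a component can meet $\Lambda_1$ only on the event $\cA(a)$. Take $C_*$ large. By Proposition \ref{prop:perc}(ii), for $b\subset\Lambda_1$ the edges $b'$ at distance more than $Ck_*a$ do not lower the infimum below $e\cdot b$. So we can take
\begin{align*}
R_0=C\min(\mathcal R,a)+Ck_*a\,\mathbf 1_{\cA(a)} .
\end{align*}
As $k_*$ is independent of $\cA(a)$, Proposition \ref{prop:perc}(i) gives $\EE R_0^2\leq Ca^{7/4}\leq Ch^{-7/3}$. The values of $\Phi_0$ on two open sides of a triangle agree unless the triangle is good and belongs to a large component. In that case they differ by at most $C_*a^{-3/4}\leq Ch$.

We now extend $\Phi_s$ to the plane. In a triangle with no open side set $\Phi_s=e\cdot x$. In any other triangle which is not good, give $\Phi_s$ the common value of the open sides. In a good triangle with open sides $[i,j]$ and $[i,k]$ set
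\begin{align*}
\Phi_0=\Phi_0([i,j])+\big(\Phi_0([i,k])-\Phi_0([i,j])\big)\,\tau(\beta_k-\beta_j),
\end{align*}
where $\tau$ is smooth, equal to $0$ on $(-\infty,-1/8]$ and to $1$ on $[1/8,\infty)$.

In a good triangle $|\zeta_i|,|\zeta_j|,|\zeta_k|\in[1,2]$, and $\zeta_i$ has the sign opposite to the other two. On the band we have $|\sum_l\beta_l\zeta_l|\leq1/4$, which forces $1/4\leq\beta_i\leq3/4$. Hence $\Phi_0$ is locally constant, with the value assigned to the edge, near the points of the band on either open side. Moreover, on the band its gradient is supported where $\beta_i,\beta_j,\beta_k\geq1/16$. Around a grey site all six edges are open and no triangle is good. This proves the regularity stated in (a).

Finally, $\nabla^\perp\beta_j=S^{-1}(u_j-\beta_j\sum_lu_l)$, so $\nabla^\perp\Phi_0$ is a combination of the $u_l$. We multiply the coefficients by a smooth function of $\beta_i\beta_j\beta_k$ which vanishes near $0$ and equals $1$ above $16^{-3}$. This does not change them on the band, and gives the required $c_j$.
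\end{proof}

For $\Upsilon\in C_c^\infty((-2,2))$ define
\begin{align}\label{eq:V}
V=h\Upsilon(\psi/h)\nabla^\perp\bar\Phi_0=\sum_jY_ju_j,\qquad Y_j=h\Upsilon(\psi/h)\bar c_j .
\end{align}
Note that $\nabla\cdot V=-\Upsilon'(\psi/h)A_0\bar\Phi_0$. Let $M(x)=1+\sum|\zeta_i|$, where the sum is over the vertices of the triangle containing $x$.

\begin{lemma}\label{lem:energy}
Let $\Theta$ be smooth and supported in $J_s$, with $|\Theta|+w|\Theta'|\leq C$. Then $G=\Theta(\psi)(\bar\Phi_s-e\cdot x)$ and its gradient have moments of all orders, and
\begin{align}\label{eq:G}
\|G\|\leq Cw^{-2/3},\qquad\|\nabla G\|+\|\partial G\|\leq Cw^{-5/3}.
\end{align}
Moreover, with $Y=(Y_j)_j$,
\begin{gather}
\|V\|+h\|\nabla\cdot V\|+\|Y\|+\|A_0Y\|\leq Ch^{8/3},\label{eq:Vsharp}\\
h^{-2}|Y_j|+h^{-1}\big(|\nabla Y_j|+|\partial Y_j|\big)+|\nabla\partial_jY_j|+|\partial\partial_jY_j|\leq CM.\label{eq:Vcrude}
\end{gather}
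\end{lemma}

\begin{proof}
Let $x$ lie in a triangle with a vertex at the origin. The variable $\psi(x)$ is Gaussian with variance bounded below, so $\EE[M^2\mathbf 1_{\psi(x)\in J_s}]\leq Cw$. Also $|\nabla\psi|\leq CM$. By Lemma \ref{lem:pot} and \eqref{eq:bessel},
\begin{align*}
|G|^2+w^2\big(|\nabla G|^2+|\partial G|^2\big)\leq CM^2\,\mathbf 1_{\psi\in J_s}\,\EE[R_s^2\mid\zeta].
\end{align*}
The last factor is independent of the others. The expectation is thus at most $Cw\cdot w^{-7/3}$, which is \eqref{eq:G}. The moments are finite because $R_s$ has exponential tails.

Since $A_0\psi=0$, we have $A_0Y_j=h\Upsilon(\psi/h)A_0\bar c_j$. So the square of each quantity in \eqref{eq:Vsharp} is bounded pointwise by $Ch^4M^2\mathbf 1_{\psi\in J_0}\PP(\cA(a)\mid\zeta)$. This has expectation at most $Ch^4\cdot h\cdot h^{1/3}$.

For \eqref{eq:Vcrude} we use only $|c_j|+|\nabla c_j|\leq Ch$. A derivative of $\Upsilon(\psi/h)$ costs a factor $CM/h$. A derivative of $\bar c_j$ in the amplitudes costs $C/h$, by \eqref{eq:bessel}. To take a second one, write $\partial_j\bar c_j=\sum_ip_i'(\zeta_j)\,\overline{c_j^{\,i}}$, where $c_j^{\,i}$ is $c_j$ with $\sigma_j$ set equal to $i$, and apply \eqref{eq:bessel} again.
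\end{proof}

\subsection{Transport across the level lines}

From now on
\begin{align}\label{eq:h}
h=h_0\max\{\lambda^{3/7},\eps^{3/13}\},
\end{align}
where $h_0\leq1$ is a small constant depending only on $\varphi$. We choose it so that $\|V\|\leq h/2$ for the two profiles $\Upsilon$ used in Section \ref{ssec:proofD}. This is possible by \eqref{eq:Vsharp}. Later constants may depend on $h_0$. In particular
\begin{align}\label{eq:hbounds}
\lambda\leq Ch^{7/3},\qquad\eps\leq Ch^{13/3}.
\end{align}

The next estimate is the point at which the time dependence of the field is used. It involves $\nabla\theta$, although the form $\cE$ gives no control of $\nabla\theta$ that is uniform in $\kappa$.

\begin{proposition}\label{prop:gate}
The field \eqref{eq:V} satisfies $|\av{V\cdot\nabla\theta}|\leq\|V\|+C(hD_\lambda)^{1/2}$.
\end{proposition}

\begin{proof}
By \eqref{eq:h}, one of three cases occurs.

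If $\lambda\geq h^{7/3}$, write $\av{V\cdot\nabla\theta}=\av{V\cdot e}-\av{\chi\,\nabla\cdot V}$. The last term is at most $C\lambda^{-1/2}D_\lambda^{1/2}h^{5/3}\leq C(hD_\lambda)^{1/2}$.

If $\kappa\geq h^{13/3}/2$, then $\|V\|\|\nabla\theta\|\leq Ch^{8/3}\kappa^{-1/2}D_\lambda^{1/2}\leq C(hD_\lambda)^{1/2}$.

In the remaining case $\eps_\rho\asymp\eps\asymp h^{13/3}$. Put
\begin{align*}
\nu_m=\frac{\sqrt{\mu_m}\,\alpha_m}{1+\alpha_m^2},\qquad Z_j=\sum_m\nu_m\partial_{j,m},\qquad\Xi_j=\sum_m\nu_m\xi_{j,m}.
\end{align*}
The adjoint of $Z_j$ is $Z_j^*=\Xi_j-Z_j$, and
\begin{align}\label{eq:weights}
Z_jA-AZ_j=\eps_\rho\,u_j\cdot\nabla,\qquad\sum_{\alpha_m>0}\nu_m^2\big(\alpha_m^{-1}+1+\alpha_m\big)\leq2\eps_\rho .
\end{align}
With $G=\sum_jZ_j^*Y_j$, integration by parts gives
\begin{align}\label{eq:comm}
\eps_\rho\av{V\cdot\nabla\theta}=\av{G\,A\theta}+\sum_j\av{A_0Y_j\,Z_j\chi}+\sum_j\av{A_1Y_j\,Z_j\chi}.
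\end{align}
This holds first with any element of $\mathcal C$ in place of $\chi$, and then by density. We show that each of the three terms is at most $C\eps(hD_\lambda)^{1/2}$. At each point at most three of the $Y_j$ are nonzero.

Since $Y_j$ is slow, $G=\sum_j(\Xi_jY_j-\eps'\partial_jY_j)$ for some $0\leq\eps'\leq\eps_\rho$. The Gaussian variable $\Xi_j$ has variance at most $2\eps$. In $\cE(G)$, the terms in which $\partial_{j,m}$ falls on $\Xi_j$ contribute at most $C\eps\|Y\|^2$, by \eqref{eq:weights}. For the other terms we use \eqref{eq:Vcrude}. Altogether
\begin{align*}
\cE(G)\leq C\big(\eps\|Y\|^2+\lambda\eps h^4+\eps^2h^2+\eps^2(\lambda h^2+\eps)\big)\leq C\eps^2h .
\end{align*}
By \eqref{eq:corr}, the first term in \eqref{eq:comm} equals $\cE(\theta,G)$ and has the required size.

By \eqref{eq:weights}, $\sum_j\av{|Z_j\chi|^2}\leq2\eps D_\lambda$. So the second term is at most $Ch^{8/3}\eps^{1/2}D_\lambda^{1/2}\leq C\eps(hD_\lambda)^{1/2}$.

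For the third term, let $F$ be slow and $\alpha_m>1$. Then $\xi_{k,m}F=\partial_{k,m}^*F$, and $\partial_{k,m}$ commutes with $Z_j$. Hence $\av{\xi_{k,m}F\,Z_j\chi}=\av{Z_j^*F\,\partial_{k,m}\chi}$, and the third term equals
\begin{align*}
\sum_{j,k}\sum_{\alpha_m>1}\sqrt{\mu_m}\,\av{Z_j^*(u_k\cdot\nabla Y_j)\,\partial_{k,m}\chi}.
\end{align*}
By \eqref{eq:Vcrude} and the Cauchy--Schwarz inequality, this is at most $C\eps^{1/2}(\eps^{1/2}h+\eps)D_\lambda^{1/2}\leq C\eps hD_\lambda^{1/2}$.
\end{proof}

\section{Eddy diffusivity and Lagrangian chaos}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:D}}\label{ssec:proofD}

We have to show that $D_\lambda\asymp h$. Fix $\Upsilon_1\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and let $\Upsilon_2(z)=z\Upsilon_1(z)$.

\subsubsection*{Upper bound}
The function $\Theta_0(z)=\Upsilon_2'(z/h)$ equals $1$ on $[-h,h]$. Using a dyadic partition of unity, write $1-\Theta_0=\sum_{s\neq0}\Theta_s$ with $\Theta_s$ as in Lemma \ref{lem:energy}. Set
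\begin{align*}
f=\sum_s\Theta_s(\psi)\bar\Phi_s=e\cdot x+\sum_s\Theta_s(\psi)(\bar\Phi_s-e\cdot x).
\end{align*}
We sum \eqref{eq:G} over the levels and use \eqref{eq:slow} and \eqref{eq:hbounds}. This gives
\begin{align*}
\|\nabla f\|\leq Ch^{-5/3},\qquad\cE(f)\leq C\big(\lambda h^{-4/3}+\eps h^{-10/3}\big)\leq Ch .
\end{align*}
The terms of $f$ with $s\neq0$ are annihilated by $A_0$. Therefore $A_0f=\Theta_0(\psi)A_0\bar\Phi_0=-\nabla\cdot V$, where $V$ is the field \eqref{eq:V} with profile $\Upsilon_2$.

Apply \eqref{eq:corr} with $G=\theta-f$. Since $\av{G\,AG}=0$, we obtain
\begin{align*}
D_\lambda&=\cE(\theta,f)+\av{(\theta-f)Af}\\
&=\cE(\theta,f)+\av{V\cdot\nabla\theta}-\av{V\cdot\nabla f}+\av{\chi\,A_1f}.
\end{align*}
The first and last terms are at most $C(hD_\lambda)^{1/2}$, the latter by \eqref{eq:fast}. The second is bounded by Proposition \ref{prop:gate}. The third is at most $Ch^{8/3}h^{-5/3}$. Hence $D_\lambda\leq C(hD_\lambda)^{1/2}+Ch$, that is, $D_\lambda\leq Ch$.

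\subsubsection*{Lower bound}
We now build the functions $\Phi_s$ for the unit vector $e'$ with $(e')^\perp=e$. Let $V$ be the field \eqref{eq:V} with profile $\Upsilon_1$. Let $\Phi^\sharp$ equal $\bar\Phi_h$ on the band of level $h$ and $\bar\Phi_{-h}$ on the band of level $-h$. These bands contain the support of $\Upsilon_1'(\psi/h)$. Put
\begin{align*}
g=\Upsilon_1'(\psi/h)\big(\bar\Phi_0-\Phi^\sharp\big),\qquad W=V+g\nabla^\perp\psi .
\end{align*}
The function $g$ is stationary. As above, $\|\nabla g\|\leq Ch^{-5/3}$ and $\cE(g)\leq Ch$.

We claim that $\nabla\cdot W=0$ and $\av W=he$. On each component of $\{|\psi|>h/2\}$, let $\hat\Phi$ be the infimum of $e'\cdot y$ over that component. By (P3), the diameter of the component of a given point has exponential tails. Let
\begin{align*}
F=\Upsilon_1(\psi/h)\bar\Phi_0+\big(1-\Upsilon_1(\psi/h)\big)\hat\Phi .
\end{align*}
Then $F-e'\cdot x$ is stationary and integrable together with its gradient, so $\av{\nabla^\perp F}=e$. Moreover
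\begin{align*}
W=h\nabla^\perp F+h\big(\hat\Phi-\Phi^\sharp\big)\nabla^\perp\big[\Upsilon_1(\psi/h)\big].
\end{align*}
The factor $\hat\Phi-\Phi^\sharp$ is constant on each component of $\{h/2<|\psi|<2h\}$. So the last term is a sum, over these bounded components, of smooth compactly supported divergence-free fields. Each of them has integral zero. Assign each component, in a shift-covariant way, to a lattice cell. Stationarity and Fubini's theorem then show that the sum has mean zero. This proves the claim.

It follows that $\av{W\cdot\nabla\theta}=h$. By \eqref{eq:corr} and the antisymmetry of $A_1$,
\begin{align*}
h=\av{V\cdot\nabla\theta}+\av{g\,A_0\theta}=\av{V\cdot\nabla\theta}+\cE(\theta,g)+\av{\chi\,A_1g}.
\end{align*}
Proposition \ref{prop:gate} and \eqref{eq:fast} bound the right-hand side by $h/2+C(hD_\lambda)^{1/2}$. Hence $D_\lambda\geq ch$. \qed

\subsection{Proof of Theorem \ref{thm:L}}\label{ssec:chaos}

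In this subsection $\eta$ ranges over a Euclidean space, $\psi=\sum_j\eta_j\varphi_j$ is a function on $\T^2$, and $\partial$ is the gradient in $\eta$. Other symbols are redefined as needed.

\subsubsection*{Fisher information}
Consider the process formed by $\eta$, the position $x$, and the direction of a tangent vector $v$ transported by the flow. Integrals are taken with respect to the product of the standard Gaussian measure in $\eta$ and the uniform probability measures in the other two variables. We start the process from this measure.

For frozen $\eta$, let $\tilde A$ be the lift of $u\cdot\nabla$ to positions and directions, and let $\sigma=v\cdot\nabla u\,v/|v|^2$. Then $\frac d{dt}\log|v|=\sigma$, and the vector field $\tilde A$ has divergence $-2\sigma$. By the Feynman--Kac formula the density $f_t$ of the process is smooth and positive, and $f_t$, $1/f_t$ and their derivatives grow at most exponentially in $|\eta|$. So we may integrate by parts, and we find the identity of \cite{BBP2}:
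\begin{align*}
\frac d{dt}\int f_t\log f_t=2\int\sigma f_t-\alpha\,\cI(f_t),\qquad\cI(f)=\int\frac{|\partial f|^2}{f}.
\end{align*}
Let $f=t^{-1}\int_0^tf_s\,ds$. The entropy is nonnegative and vanishes initially, and $\cI$ is convex. Also, the average of $\log|\nabla X_t\,v|$ over unit vectors $v$ is $\log\|\nabla X_t\|+O(1)$. Therefore, as $t\to\infty$,
\begin{align}\label{eq:fisher}
\int\sigma f\to\mathsf L,\qquad\limsup\cI(f)\leq\cI_*:=2\mathsf L/\alpha .
\end{align}
The marginal of $f$ in $(x,\eta)$ is always the reference measure. Let $G$ be locally Lipschitz, and let $G$ and its derivatives grow at most polynomially in $\eta$. The forward equation gives $\int f\tilde AG=\alpha\int\partial f\cdot\partial G+O(1/t)$, and so
\begin{align}\label{eq:test}
\Big|\int f\,\tilde AG\Big|\leq\alpha\,\cI(f)^{1/2}\Big(\int f|\partial G|^2\Big)^{1/2}+O(1/t).
\end{align}
Finally, $p=\nabla\psi\cdot v$ is conserved for frozen $\eta$.

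\subsubsection*{Lower bound}
The map $(x,\eta)\mapsto\nabla\psi$ is a submersion. By Sard's theorem, $\psi$ is a Morse function for some $\eta$. It has a saddle, and the periods of the closed streamlines that approach the saddle diverge. Hence there is a closed streamline at which the period has a nonzero derivative with respect to the level.

Near this streamline and this value of $\eta$ we have smooth coordinates $(E,\phi,\eta)$, with $E=\psi$ and $\phi\in\R/\mathbb Z$, in which $u\cdot\nabla=\Omega(E,\eta)\partial_\phi$. Changing the sign of $\phi$ if necessary, we have $\Omega'=\partial_E\Omega\geq c$. Fix a nonzero smooth cutoff $\beta(E,\eta)\geq0$ with compact support in this chart. Describe directions by $z=p/(\nabla\phi\cdot v)\in\R\cup\{\infty\}$. Then $\tilde A\beta=0$ and $\tilde Az=-\Omega'z^2$. For $\delta\in(0,1]$ put $y=z/\delta$.

We first show that $f$ cannot concentrate near $z=0$. At $z=0$ we have $\partial_jz=(\nabla\varphi_j\cdot v)/(\nabla\phi\cdot v)$. By the spanning hypothesis there is $z_0>0$ such that $|\partial z|\geq c$ for $|z|\leq z_0$, on the support of $\beta$. Let $\tau(z)\in[0,1]$ be a smooth cutoff supported in $|z|<z_0$ and equal to $1$ on $|z|\leq z_0/2$. The bounded vector field
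\begin{align*}
Y=\beta\,\tau(z)\arctan(y)\,\frac{\partial z}{|\partial z|^2}
\end{align*}
has Gaussian divergence $\partial\cdot Y-\eta\cdot Y=\beta\tau/(\delta(1+y^2))+O(1)$. Integrate this against $f$, and use $(1+y^2)^{-1}\leq C\delta^2$ for $|z|\geq z_0/2$. We get
\begin{align}\label{eq:nonconc}
\int\frac{f\beta}{1+y^2}\leq C\delta\big(1+\cI(f)^{1/2}\big).
\end{align}

Now take $G=\beta y/(1+y^2)$. It is smooth, $|\partial G|\leq C/\delta$, and
\begin{align*}
\tilde AG=\delta\beta\,\Omega'\,\frac{y^2(y^2-1)}{(1+y^2)^2}\geq\delta\beta\,\Omega'\Big(1-\frac3{1+y^2}\Big).
\end{align*}
The integral $\int f\beta\Omega'$ is a positive constant. Choose $\delta=c/(1+\cI_*^{1/2})$ with $c$ small. Then \eqref{eq:nonconc} and \eqref{eq:test} give $\delta\leq C\alpha\cI_*^{1/2}/\delta$ in the limit $t\to\infty$. Thus $\alpha\,\cI_*^{1/2}(1+\cI_*)\geq c$. As $\alpha\leq1$, this implies $\cI_*\geq c\alpha^{-2/3}$, which is the lower bound.

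\subsubsection*{Upper bound}
We measure tangent vectors in a norm adapted to the streamlines. Let
\begin{align*}
s(x,\eta)=\min_{x'\in\T^2}\big\{|\psi(x')-\psi(x)|+|\nabla\psi(x')|^2\big\}.
\end{align*}
This function is constant on streamlines, and $s\leq|u|^2$ and $|\partial s|\leq C(1+|\eta|)$. We claim that, under the reference measure,
\begin{align}\label{eq:smallball}
\PP(s\leq b)\leq Cb^{1/4}\qquad\text{for }b\in(0,1].
\end{align}

Restrict to $|\eta|\leq N$, where $N\geq1$. If $s\leq b$, some point $x'$ of a fixed grid of mesh $\sqrt b$ satisfies $|\nabla\psi(x')|\leq CN\sqrt b$ and $|\psi(x')-\psi(x)|\leq CNb$. The vector $\nabla\psi(x')$ is a nondegenerate Gaussian, so the expected number of grid points with the first property is at most $CN^2$. For each of them, the set of $x$ with the second property and $|u(x)|\geq\varrho$ has area at most $CN^2b/\varrho^2$. To see this, divide the torus into squares of side $c\varrho/N$. On each square that meets the set, one partial derivative of $\psi$ stays above $\varrho/4$ in absolute value. Therefore
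\begin{align*}
\PP(s\leq b)\leq\PP(|\eta|>N)+C\varrho^2+CN^4b/\varrho^2 .
\end{align*}
Taking $\varrho=1/N=b^{1/8}$ proves \eqref{eq:smallball}. In particular $\EE s^{-1/5}<\infty$.

Define
\begin{align*}
\delta=\alpha^{1/3}(s+\alpha^{1/3})^{1/20},\quad R^2=|u|^2+\alpha^{1/2},\quad Q=p^2+\frac{\delta^2|v|^2}{R^2},\quad G=\frac12\log\frac Q{|v|^2}.
\end{align*}
Let $\sigma_u$ be the value of $\sigma$ in the direction of $u$. Then $|\sigma-\sigma_u|\leq2|\nabla u|\,|p|/(|u||v|)$. Since $p$ and $\delta$ are conserved for frozen $\eta$,
\begin{align*}
|\tilde AG+\sigma|=\frac{\delta^2|v|^2}{R^2Q}\,\Big|\sigma-\frac{|u|^2}{R^2}\sigma_u\Big|\leq|\nabla u|\,\frac{\delta+\alpha^{1/2}}{R^2}.
\end{align*}
The right-hand side depends only on $(x,\eta)$, and $u(x)$ is a nondegenerate Gaussian vector in $\R^2$. Using $s\leq|u|^2$, we bound its expectation by
\begin{align*}
C\alpha^{1/3}+C\big(\alpha^{1/3+1/60}+\alpha^{1/2}\big)\log(2/\alpha)\leq C\alpha^{1/3}.
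\end{align*}
Next, $|\partial G|\leq CR/\delta+C(1+|\eta|)\alpha^{-1/3}+C\alpha^{-1/4}$. By the Cauchy--Schwarz inequality and $\EE s^{-1/5}<\infty$, we get $\int f|\partial G|^2\leq C\alpha^{-2/3}$. Now \eqref{eq:fisher} and \eqref{eq:test} give
\begin{align*}
\mathsf L\leq C\alpha^{1/3}+C\alpha^{1/6}\mathsf L^{1/2},
\end{align*}
and so $\mathsf L\leq C\alpha^{1/3}$. \qed

\section{Proof of Proposition \ref{prop:perc}}\label{sec:perc}

Let $U_j$ be i.i.d.\ uniform on $[-1/2,1/2]$, and let $\omega^t$ be the colouring in which $j$ is $+$ when $U_j+t>0$. We realize the labels by declaring $j$ grey when $|U_j|\leq q$, giving the other sites their colour in $\omega^0$, and marking them independently. Weakly and strictly $+$ paths are then the $+$ paths of $\omega^q$ and $\omega^{-q}$ respectively. Throughout, $qn^{3/4}\leq c_0$.

\subsection{Controlling the grey sites}

The following is a version of Kesten's stability argument \cite{Ke}; see also \cite{GPS}. Let $U$ be a lattice parallelogram with sides between $n/2$ and $6n$. Let $100\leq m\leq n/25$, and let $J\subset\partial U$ be a connected set of diameter at least $m$. For a set of sites $I$, let $E$ be the event that a $+$ path joins $I$ to $J$ in $U$. Put $E^\ast=\{\omega^q\in E,\ \omega^{-q}\notin E\}$.

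\begin{lemma}\label{lem:piv}
\emph{(a)} If $I\subset\partial U$ is connected, has diameter at least $m$, and is at distance at least $n/2$ from $J$, then $\PP(E^\ast)\leq C(n/m)^{5/4}qn^{3/4}$.

\emph{(b)} If $I\subset\Lambda_2$ and $\Lambda_{n/4}\subset U$, then
\begin{align*}
\PP\big(E^\ast\cap\cA(n/4)\big)\leq C(n/m)^{5/4}qn^{1/2}\max_{1\leq r\leq n/4}r^{1/4}\PP(\cA(r)).
\end{align*}
\end{lemma}

\begin{proof}
On $E^\ast$ there is a site $x$ which changes colour at a time $t\in[-q,q]$ and is pivotal for $E$ in $\omega^t$. We bound the probability of this for each $x$, and integrate over $t$.

Let $\ell=m/4$, and suppose that one of $I,J$ is disjoint from $x+\Lambda_\ell$. Suppose also that the other is either disjoint from this box or a connected subset of $\partial U$ not contained in it. Let $k=\min\{\ell,\operatorname{dist}(x,\partial U)\}$. If $x$ is pivotal, four alternating arms go from $x$ to distance $k-1$.

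If $2k+2<\ell$, there are in addition a $+$ arm and a $-$ arm in $U$ from distance $2k+2$ to distance $\ell$. The $+$ arm is part of the path from $I$ to $J$. If the $-$ arm were missing, a $+$ path in this annulus would separate $x$ from the outside of the box within $U$. It would meet both the union of $I$ with the path from $x$ to $I$, and the union of $J$ with the path from $x$ to $J$. Then $x$ would not be pivotal.

These two arms lie in a half-plane whose boundary is at distance $k$ from $x$. By (P2), the local event just described has probability at most $C(1+k)^{-1/4}/\ell$. The sum over $x\in U$ is at most $Cn^2\ell^{-5/4}$. This proves (a).

For (b), let $M$ be the maximum in the statement. If $|x|\geq n/10$, the local event applies, and it is independent of $\cA(n/20)$. These sites contribute at most $Cq\,n^2\ell^{-5/4}Mn^{-1/4}$. If $|x|<n/10$, we use the four arms from $x$ to distance $|x|/2$ and the independent event $\cA(|x|/3)$. These sites contribute at most $CqM\sum_{|x|<n/10}(1+|x|)^{-3/2}\leq CqMn^{1/2}$.
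\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:perc}(i)]
Take $U=\Lambda_n$, $I=\partial\Lambda_2$, $J=\partial U$ and $m=n/25$, with $n\geq2500$. On $\cA(n)$, either $\omega^0$ has arms of both colours, or the event of Lemma \ref{lem:piv}(b) occurs for one of the two colours. By (P1),
\begin{align*}
n^{1/4}\PP(\cA(n))\leq C+Cqn^{3/4}\max_{1\leq r\leq n/4}r^{1/4}\PP(\cA(r)).
\end{align*}
The claim follows by induction on $n$, provided that $Cc_1\leq1/2$.
\end{proof}

From now on $qn^{3/4}\leq c_1$, so the maximum in Lemma \ref{lem:piv}(b) is bounded.

\subsection{Controlling the length of interfaces}

An \emph{interface} of $\omega^0$ is a line through the midpoints of successive edges whose ends have different colours. We consider interfaces which start from the horizontal axis, enter the upper half-plane, and stop if they return to the axis. Let $\Sigma$ be the strip of heights between $n/3$ and $2n/3$.

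\begin{lemma}\label{lem:length}
For every $\delta>0$ there is $c_2>0$ such that, for large $n$, the following holds with probability at least $1-\delta$. Every interface which starts in $[-2n,2n]\times\{0\}$ and reaches height $n$ crosses, before that time, at least $c_2n^{7/4}$ edges contained in $\Sigma$.
\end{lemma}

\begin{proof}
Let $N$ be a large integer, $r=\lfloor n/(40N)\rfloor$ and $H_i=\lceil n/3\rceil+6ri$ for $0\leq i\leq N$. Fix a starting edge and explore its interface $\gamma$, revealing the ends of the edges that it crosses. By symmetry we may suppose that $+$ is on its left. Let $t_i$ be the first time that a site of height $H_i$ is revealed. By (P2), $\PP(t_0<\infty)\leq C/n$.

We claim that, given the exploration up to a finite $t_i$, the following has probability at least $c$: either $t_{i+1}=\infty$, or $\gamma$ crosses at least $cr^{7/4}$ edges of $\Sigma$ between $t_i$ and $t_{i+1}$. Here $c$ does not depend on $N$. Granting the claim, the probability that some interface reaches height $n$ with fewer than $cr^{7/4}$ such edges is at most $Cn\cdot(C/n)(1-c)^N$. This proves the lemma.

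To prove the claim, move the origin to the site of height $H_i$ just revealed. The tip of $\gamma$ is now at height $-1/2$, and its past lies strictly below. Let $\omega'$ agree with $\omega^0$ on the unrevealed sites and be resampled on the revealed ones. It is a critical colouring independent of the past. Let $Q=[-r,r]\times[2r,4r]$ and $Q'=[-2r,2r]\times[r,5r]$. Attach to $Q'$ the two disjoint corridors
\begin{align*}
C^+&=\big([-3r,-2r]\times[-3r,5r]\big)\cup\big([-3r,3r]\times[-3r,-2r]\big)\cup\big([2r,3r]\times[-3r,0]\big),\\
C^-&=\big([2r,5r]\times[r,5r]\big)\cup\big([4r,5r]\times[-5r,5r]\big)\\
&\qquad\cup\big([-5r,5r]\times[-5r,-4r]\big)\cup\big([-5r,-4r]\times[-5r,0]\big).
\end{align*}
The first descends on the left of the tip, passes under it, and ends at $[2r,3r]\times\{0\}$. The second descends on the right and ends at $[-5r,-4r]\times\{0\}$.

Let $\mathcal N$ be the number of horizontal edges in $Q$ such that, in $\omega'$, one end is joined to the end of $C^+$ by a $+$ path in $Q'\cup C^+$, and the other to the end of $C^-$ by a $-$ path in $Q'\cup C^-$. By (P1), $\EE\mathcal N\geq cr^{7/4}$. If two edges at distance $k$ are counted, each has two arms to distance $k/3$, and two arms go from distance $2k$ to distance $r$. This has probability at most $Ck^{-1/2}(k/r)^{1/4}$, so $\EE\mathcal N^2\leq Cr^{7/2}$. By the Paley--Zygmund inequality, $\mathcal N\geq cr^{7/4}$ with probability at least $c$.

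It remains to show that $\gamma$ crosses each counted edge $b$ if $t_{i+1}<\infty$. Follow the $+$ path from $b$. It passes under the tip, so it meets a revealed site before its last step. Let $v$ be the first one, and let $v'$ be the midpoint of an edge at $v$ which $\gamma$ has crossed. Consider the simple closed curve which runs along the $+$ path from its last crossing of height $-1/2$ before $v$ to $v$, then to $v'$, then along $\gamma$ to the tip, and then horizontally back.

This curve lies at heights at most $-1/2$ and runs leftwards along its top, so it is oriented counterclockwise. The part of $\gamma$ before $v'$ starts outside the curve and does not meet it. It therefore arrives at $v'$ from the right of the curve, which means that $v$ is on the left of $\gamma$. Hence $v$ is $+$ in $\omega^0$. In the same way, the first revealed site on the $-$ path is $-$ in $\omega^0$.

Continue these two paths along the two sides of $\gamma$ up to the tip. We obtain a lattice circuit, at heights at most $5r$, on which the only edges with ends of different colours are $b$ and the edge at the tip. The interface enters this circuit at the tip, and it can leave only through $b$. It must leave before time $t_{i+1}$.
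\end{proof}

\subsection{Controlling the shortcuts}

\begin{lemma}\label{lem:short}
For every $\delta>0$ there is $c_3>0$, depending also on $p_*$, with the following property. If $n$ is large and $qn^{3/4}\leq c_3$, then with probability at least $1-\delta$ every route from $\Lambda_n$ to $\partial\Lambda_{2n}$ has cost at least $c_3n^{7/4}$.
\end{lemma}

\begin{proof}
Such a route crosses one of four parallelograms in the short direction. By symmetry, and after dividing $\delta$ by four, it suffices to consider routes from the bottom to the top of $R=[-2n,2n]\times[0,n]$ inside $R$. Cover the edges of the bottom side by at most $C/\varrho$ segments $I$ of length $m=\varrho n$, where $\varrho$ is small.

Let $U=[-3n,3n]\times[0,n]$. An edge in $R\cap\Sigma$ is \emph{tied} to $I$ if, in $\omega^0$, one of its ends is joined to $I$ in $U$ by a $+$ path and the other by a $-$ path. It is \emph{firmly tied} if these paths can be chosen strictly $+$ and strictly $-$, and the two triangles containing the edge have no grey vertex. We discard five events.
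\begin{enumerate}
\item For some $I$, one of $\omega^q,\omega^{-q}$ has three alternating arms in the upper half-plane from $I$ to distance $n/4$. By (P2) this has probability at most $C\varrho$. We fix $\varrho$ so that this is at most $\delta/5$.
\item The conclusion of Lemma \ref{lem:length}, applied with $\delta/5$, fails. This fixes $c_2$.
\item For some $I$ and one of the colours, a weak path joins $I$ to the top in $R$, but no path of that colour does so in $\omega^0$. By Lemma \ref{lem:piv}(a) this has probability at most $C_\varrho qn^{3/4}$.
\item For some $I$, more than $c_2n^{7/4}/2$ edges are tied but not firmly tied. Apply Lemma \ref{lem:piv}(b) with the origin at an end of the edge and with $J$ equal to our segment. A given edge is tied but not firmly tied with probability at most $C_\varrho qn^{1/2}+Cqn^{-1/4}$; the second term accounts for a grey vertex in its two triangles. By Markov's inequality the event has probability at most $C_\varrho qn^{3/4}/c_2$.
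\item For some $I$, at least $c_2n^{7/4}/2$ edges are firmly tied, but fewer than $c_4n^{7/4}$ of them lie in two good triangles. Condition on the variables $U_j$, and select a fixed proportion of the firmly tied edges whose pairs of triangles are disjoint. Each selected edge lies in two good triangles with probability at least $p_*^4$, independently. So for small $c_4>0$ the probability of this event tends to zero as $n\to\infty$.
\end{enumerate}
If $c_3$ is small and $n$ is large, the total probability is at most $\delta$. Suppose that none of these events occurs, and let $P$ be a route in $R$ from an edge of $I$ to the top.

The route is accompanied by weak paths of both colours. By (3), $\omega^0$ has a $+$ path and a $-$ path from $I$ to the top in $R$. Between them runs an interface from $I$ to the top, and all its edges in $\Sigma$ are tied to $I$. By (2), (4) and (5), at least $c_4n^{7/4}$ firmly tied edges lie in two good triangles. It is now enough to show that $P$ passes through every firmly tied edge $b$, since its cost is then at least $c_4n^{7/4}/2$.

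Let $y^+$ and $y^-$ be the first points at which the two strict paths from $b$ meet $I$. Suppose that $P$ does not start between $y^+$ and $y^-$. Say that $y^+$ lies between the start of $P$ and $y^-$. The weakly $-$ path that accompanies $P$, the strictly $+$ path, and the strictly $-$ path are then three alternating arms in $\omega^{-q}$. This is excluded by (1), and the other case is symmetric.

So $P$ starts between $y^+$ and $y^-$. It enters the region enclosed by the segment $[y^+,y^-]$, the two strict paths, and $b$. The strict paths consist of closed edges, so $P$ can reach the top only through $b$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:perc}(ii)}

We use a Peierls argument. Apply Lemma \ref{lem:short} with $n=a$ and a small $\delta$ chosen below. Call $z\in a\LL$ \emph{bad} if some route from $z+\Lambda_a$ to $z+\partial\Lambda_{2a}$ has cost less than $c_3a^{7/4}$. This event has probability at most $\delta$ and depends only on the labels in $z+\Lambda_{2a}$.

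Let $k\geq14$, and consider a route from $\Lambda_a$ to $\partial\Lambda_{ka}$. Record the nearest point of $a\LL$ along the route, starting from its last visit to norm $4a$, and erase loops. The first $k-7$ points form a self-avoiding sequence with steps of norm $a$, in the region $4a\leq|z|\leq(k-4)a$. There are at most $C8^k$ such sequences. From each of them select, by a fixed rule, at least $(k-7)/81$ points at mutual distances at least $5a$.

The selected points are bad independently. So the probability that, for some sequence, at least half of them are bad is at most
\begin{align*}
C\,16^k\,\delta^{(k-7)/162}\leq Ce^{-k},
\end{align*}
once $\delta$ is small enough. Let $k_*$ be the least integer, at least $14$, such that this event occurs for no $k\geq k_*$. It depends only on the labels outside $\Lambda_a$, and $\PP(k_*>k)\leq Ce^{-k}$.

For $k\geq k_*$, the route crosses the disjoint annuli around at least $(k-7)/162$ points which are not bad. Its cost is therefore at least $c\,k\,a^{7/4}$. \qed

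\end{document}
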